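\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}\newcommand{\G}{\mathbb G}
\newcommand{\e}{\varepsilon}\newcommand{\om}{\omega}\newcommand{\ka}{\kappa}
\newcommand{\bmu}{\bar\mu}\newcommand{\bj}{\mathbf j}
\newcommand{\cO}{\mathcal O}\newcommand{\cG}{\mathcal G}\newcommand{\cF}{\mathcal F}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\spec}{spec}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\title{\bf Quasi-periodic solutions of nonlinear wave equations on $\T^d$\\
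without second order Melnikov conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct small $C^\infty$ quasi-periodic solutions of
$u_{tt}-\Delta u+V(x)u+a(x)u^3+O(u^4)=0$ on $\T^d$, in any dimension and with any number of
frequencies. We assume a Diophantine condition on the tangential frequencies, the twist
condition, and finitely many first order non-resonance conditions. This removes from the
theorem of Berti and Bolle the second order Melnikov conditions, the non-degeneracy
conditions, and every Diophantine condition on the normal frequencies. The proof rests on a
bound for a Krein index which is preserved along the multiscale analysis.

\smallskip\noindent
{\it Keywords:} nonlinear wave equation, quasi-periodic solutions, multiplicative potential,
multiscale analysis, Krein signature.
\end{abstract}

\section{Introduction}

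\subsection{Main result and historical context}

The subject of this paper is the autonomous wave equation
\begin{equation}\label{NLW}
u_{tt}-\Delta u+V(x)u+g(x,u)=0,\qquad x\in\T^d,\quad d\ge1,
\end{equation}
where $V,g$ are real and $C^\infty$, $g(x,u)=a(x)u^3+O(u^4)$, and $-\Delta+V>0$.
Let $(\Psi_j)$ be a real orthonormal eigenbasis of $-\Delta+V$, with eigenvalues $\mu_j^2$,
$0<\mu_0\le\mu_1\le\dots$. Select tangential sites $\mathbb S=\{j_1,\dots,j_\nu\}$ and put
$\bmu=(\mu_{j_1},\dots,\mu_{j_\nu})$. The other $\mu_j$ are the normal frequencies.
The linear equation has the solutions $v(\bmu t,x)$, where
\begin{equation}\label{v}
v(\varphi,x)=\sum_{i=1}^\nu\sqrt{2\xi_i/\bmu_i}\,\cos\varphi_i\,\Psi_{j_i}(x),\qquad \xi_i>0 .
\end{equation}
\begin{itemize}
\item What must be known about the normal frequencies in order to continue these solutions
to solutions of \eqref{NLW}?
\end{itemize}

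For $d=1$ the problem goes back to Kuksin \cite{Ku}, Wayne \cite{Wa}, Craig--Wayne \cite{CW}
and P\"oschel \cite{Po}. For $d\ge2$, Bourgain found periodic solutions \cite{Bo95}, and
quasi-periodic ones when $V$ is replaced by a Fourier multiplier serving as an external
parameter \cite[Ch.~20]{Bo05}. Wang \cite{W} treated a Klein--Gordon equation with no
parameters and a regularized nonlinearity. The forced version of \eqref{NLW} is studied in
\cite{BB12}. For \eqref{NLW} itself, the best result known to us is Theorem 1.2.1 of Berti
and Bolle \cite{BB20}. Besides Diophantine conditions on $\bmu$ and the twist condition, it
assumes:
\begin{itemize}
\item[(a)] $|\bmu\cdot\ell+\mu_j|\ge\gamma_0\langle\ell\rangle^{-\tau_0}$ for all
$\ell\in\Z^\nu$ and $j\notin\mathbb S$;
\item[(b)] $|\bmu\cdot\ell+\mu_j\pm\mu_k|\ge\gamma_0\langle\ell\rangle^{-\tau_0}$, trivial
cases excepted, for all $\ell$, all $k\notin\mathbb S$, and all $j$ in a finite set of normal
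sites which depends on $(V,a)$;
\item[(c)] finitely many non-degeneracy conditions on the shift of the normal frequencies
caused by the nonlinearity.
\end{itemize}
In finite dimension, second order Melnikov conditions such as (b) are known to be
unnecessary \cite{Bo97,XY}. We remove (b) and (c) for \eqref{NLW}, and we replace (a) by
finitely many conditions.

\subsection{Statement of the main results}

The hypotheses are the following.
\begin{itemize}
\item[(H1)] {\bf (Diophantine condition)} There are $\gamma_0,\tau_0>0$ such that
$|\bmu\cdot M\bmu-n|\ge\gamma_0|M|^{-\tau_0}$ for all $n\in\Z$ and all non-zero positive
semidefinite symmetric matrices $M$ with integer entries.
\item[(H2)] {\bf (Twist condition)} $\det\mathcal A\ne0$, where
$\mathcal A_{ik}=\frac{3(2-\delta_{ik})}{4\bmu_i\bmu_k}\int_{\T^d}a\,\Psi_{j_i}^2\Psi_{j_k}^2\,dx$.
\item[(H3)$_K$] {\bf (Non-resonance up to order $K$)} $\bmu\cdot\ell\ne\mu_j$ for all
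$|\ell|\le K$ and all $j$, except for the pairs $(\ell,j)=(e_i,j_i)$.
\end{itemize}
Condition (H1) follows from the quadratic Diophantine condition of \cite{BB20}, which
concerns all integer matrices. Condition (H2) is the twist condition of \cite{BB20}. Since
$\mu_j\to\infty$, (H3)$_K$ consists of finitely many inequalities.

Let $K(\e)$ be the supremum of the integers $K$ such that $|\bmu\cdot\ell-\mu_j|>\e$ for all
pairs occurring in (H3)$_K$. If (H3)$_K$ holds, then $K(\e)\ge K$ for small $\e$.
Fix a compact cube $\Xi\subset(0,\infty)^\nu$. By the \emph{data} we mean
$d,\mathbb S,\tau_0,\Xi$ and an upper bound for
$\|V\|_{L^\infty}+\|a\|_{L^\infty}+\mu_0^{-1}+\|\mathcal A^{-1}\|$.

\begin{theorem}[\bf Quasi-periodic solutions]\label{main}
Assume {\rm(H1)} and {\rm(H2)}. There are $K_0,c,C>0$, depending only on the data, with the
following property. If {\rm(H3)}$_{K_0}$ holds, then for all small $\e>0$:
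\begin{enumerate}
\item there is a set $\Xi_\e\subset\Xi$ with
$|\Xi\setminus\Xi_\e|\le\e^c+C/K(\e)\le|\Xi|/2$;
\item for each $\xi\in\Xi_\e$ there is a real function $u\in C^\infty(\T^\nu\times\T^d)$,
even in $\varphi$, such that $\e u(\om t,x)$ solves \eqref{NLW}, where
$\om=\bmu+\e^2\mathcal A\xi$ is Diophantine.
\end{enumerate}
The map $\xi\mapsto u$ extends to a $C^1$ map from $\Xi$ to $C^2(\T^{\nu+d})$, and
$\|u-v\|_{C^2}=O(\e)$. If {\rm(H3)}$_K$ holds for every $K$, then $|\Xi\setminus\Xi_\e|\to0$
and $u-v=O(\e)$ in every Sobolev space.
\end{theorem}

Some comments are in order.
\begin{enumerate}
\item {\bf Normal frequencies.} They may be multiple, resonant with one another, or
Liouvillian with respect to $\bmu$. Some condition of low order is needed. Indeed, suppose
that $\mu_j=\bmu\cdot\ell$ with $\sum|\ell_i|=3$ and that $av^3$ has a non-zero component
along $e^{i\ell\cdot\varphi}\Psi_j$. Projecting the equation on this mode then rules out
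$u-v=O(\e)$.
\item {\bf Measure.} Under (a) we have $K(\e)\ge\e^{-1/(2\tau_0)}$, so the excluded measure is
a power of $\e$, where \cite{BB20} states $o(1)$. On the other hand, \cite{BB20} estimates the
measure on every admissible ray of frequencies. Our estimate is $\nu$-dimensional and gives
such a statement only for most rays.
\item {\bf What is not proved.} Ideally (H1) would also be replaced by finitely many
conditions, as in the one-dimensional result \cite{Po}. We have not achieved this. We need
(H1) to separate the singular sites at scales comparable to negative powers of $\e$, a
difficulty also pointed out in \cite[\S1.2]{W}. We make no claim about linear stability.
\end{enumerate}

The hypotheses can be met by varying only the mass.

\begin{theorem}[\bf Genericity]\label{mass}
Let $V_0\in C^\infty(\T^d,\R)$, and let $\lambda_j,\Psi_j$ be the eigenvalues and
eigenfunctions of $-\Delta+V_0$. Assume that the $\lambda_j$, $j\in\mathbb S$, are simple and
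that the matrix $\big((2-\delta_{ik})\int a\Psi_{j_i}^2\Psi_{j_k}^2\big)$ is invertible. Then,
for almost every $\mathfrak m>-\lambda_0$, the potential $V=V_0+\mathfrak m$ satisfies
{\rm(H1)}, {\rm(H2)} and {\rm(H3)}$_K$ for all $K$.
\end{theorem}

\subsection{Strategy of proof}

In \cite{BB12} the eigenvalues of the linearized operator are kept away from zero because they
move monotonically when $\om$ is dilated. For \eqref{NLW} this fails on finitely many spatial
modes. In \cite{BB20} these modes are decoupled by a KAM scheme, which is the reason for (b)
and (c).

We leave them coupled. The linearized equation is self-adjoint for an indefinite form, and we
control the signature of this form on small spectral windows. If it has at most $m$ squares
of one of the two signs, then the resolvent grows at most like the power $2m+1$ of the inverse
distance to the spectrum (Lemma \ref{krein}). At the first scales we bound $m$ using
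monotonicity up to finite rank (Lemma \ref{mono}). The same $m$ works at all later scales,
since double resonances can be excluded. All losses are therefore polynomial, as a $C^\infty$
nonlinearity requires.

Several ingredients come from earlier work. The multiscale method is that of \cite{CW,Bo05},
and the dilation of $\om$ is taken from \cite{BB12,BB20}. Lemma \ref{chain} is a variant of the
separation lemmas of \cite{Bo05,BB12}. Lemma \ref{elim} adapts the semi-algebraic elimination
of double resonances of \cite{BG,Bo05}. Carrying a count of resonances through the scales by
contour arguments is in the spirit of \cite{CSZ,SW}. Lemma \ref{krein} is a quantitative use
of Pontryagin's classical theory \cite{Pon,GLR}.

\subsection{Basic notation}

We write $|\ell|$ for the maximum norm, $\|\cdot\|$ for $L^2$ norms and operator norms, and
$\|\cdot\|_S$ for the norm of $H^S(\T^{\nu+d})$. A function $h(\varphi,x)$ is identified with
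the sequence $h(\ell)\in L^2(\T^d)$ of its Fourier coefficients in $\varphi$, and ``even''
means even in $\varphi$. To \emph{eliminate} an invertible block means to pass to its Schur
complement. We set $\|H^{-1}\|=\infty$ if $H$ is not invertible, and $\Im H=(H-H^*)/2i$.
Multiplicative constants $C$ never depend on $\e$ or on the scale, and $\e$ is always small.

\section{Functional setting}

This section introduces an approximate solution and the first order form of the linearized
operator, and proves the resolvent estimates used later.

\subsection{Approximate solution}

Put $\ka=\e^2$, $D_V=(-\Delta+V)^{1/2}$ and $g_\e(x,u)=\e^{-3}g(x,\e u)$. We use
$\zeta=\mathcal A\xi\in\cO:=\mathcal A\Xi$ as parameter, and $\om=\bmu+\ka\zeta$. We have to
find real even solutions of
\[
\cF(u):=(\om\cdot\partial_\varphi)^2u+D_V^2u+\ka\,g_\e(x,u)=0 .
\]
The function $v=v_\zeta$ of \eqref{v} is holomorphic in $\zeta$ in a complex neighbourhood of
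$\cO$. So is $B_\zeta:=3av_\zeta^2$, whose Fourier support lies in $|\ell|\le2$.

Let $\Pi$ be the orthogonal projector on
$\mathcal K=\operatorname{span}\{\cos\varphi_i\,\Psi_{j_i}\}$, and let
$\mathcal D=2(\bmu\cdot\partial_\varphi)(\zeta\cdot\partial_\varphi)$. For
$w=\sum\alpha_i\cos\varphi_i\Psi_{j_i}$ and $\xi_i=\bmu_i\alpha_i^2/2$, the $i$-th component of
$\Pi(\mathcal Dw+aw^3)$ is $2\bmu_i\alpha_i((\mathcal A\xi)_i-\zeta_i)$. Hence
$\Pi(\mathcal Dv+av^3)=0$, and by (H2)
\begin{equation}\label{M}
\mathcal M_\zeta:=\Pi(\mathcal D+B_\zeta)|_{\mathcal K}\quad\text{is invertible.}
\end{equation}

\begin{lemma}\label{approx}
Under {\rm(H3)}$_{\bar r+3}$ there is $u^{(\bar r)}=v+\sum_{n=1}^{\bar r}\e^nw_n$ with
$\|\cF(u^{(\bar r)})\|_S\le C_S\e^{\bar r+1}$ for all $S$. The $w_n$ are real even trigonometric
polynomials in $\varphi$ of degree at most $n+1$. They are smooth in $(\zeta,x)$ and do not
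depend on $\bar r$.
\end{lemma}

\begin{proof}
Let $L_0=(\bmu\cdot\partial_\varphi)^2+D_V^2$. The coefficients of $\e$ and $\e^2$ in
$\cF(v+\sum\e^nw_n)$ are $L_0w_1$ and $L_0w_2+\mathcal Dv+av^3$. For $n\ge3$ the coefficient of
$\e^n$ is $L_0w_n+(\mathcal D+B_\zeta)w_{n-2}+f_n$, where $f_n$ has degree at most $n+1$ and
depends only on $v,w_1,\dots,w_{n-3}$. On even polynomials of degree at most $\bar r+3$, $L_0$
has kernel $\mathcal K$ and is invertible on $\mathcal K^\perp$. So the equation of order $n$
determines $(1-\Pi)w_n$. By \eqref{M}, the $\Pi$-component of the equation of order $n+2$
then determines $\Pi w_n$.
\end{proof}

\subsection{First order form of the linearized operator}

Given integers $p,s$, a family of real even functions $b=b_\zeta(\varphi,x)$ is
\emph{admissible} if
\[
b=\ka(B_\zeta+\e\tilde b_\zeta),\qquad
\tilde b\ \text{ bounded in }C^p(\cO;C^s(\T^{\nu+d}))\text{ uniformly in }\e .
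\]
Put $\sigma=\operatorname{diag}(1,-1)$ and $Uh=2^{-1/2}D_V^{-1/2}(h,h)$. On
$\ell^2(\Z^\nu;L^2)$ and $\ell^2(\Z^\nu;L^2\otimes\C^2)$ respectively, define
\[
L(z)=D_V^2+b-(\om\cdot\ell+z)^2,\qquad T=\sigma D_V-\om\cdot\ell+\sigma UbU^* .
\]
For a finite set $\Lambda\subset\Z^\nu$, let $L_\Lambda,T_\Lambda$ be the compressions to
$\ell\in\Lambda$, with no truncation in space, and let $G_\Lambda(z)=(T_\Lambda-z)^{-1}$. The
operator $\sigma T_\Lambda$ is self-adjoint, so $G_\Lambda(z)^*=\sigma G_\Lambda(\bar z)\sigma$.
Translation by $\ell$ identifies $G_{\Lambda+\ell}(z)$ with $G_\Lambda(z+\om\cdot\ell)$. A direct
computation gives
\begin{equation}\label{LT}
U^*\big(D_V+\sigma(\om\cdot\ell+z)\big)\sigma(T_\Lambda-z)=L_\Lambda(z)U^*,
\qquad L_\Lambda(z)^{-1}=U^*G_\Lambda(z)\sigma U .
\end{equation}
Let $\Lambda\subset[-R,R]^\nu$. Since $T_\Lambda$ is an $O(\ka)$ perturbation of a self-adjoint
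operator and $\mu_j\sim j^{1/d}$, the singular values of $G_\Lambda(i)$ satisfy
$\sum s_n^{d+1}\le CR^{\nu+d}$. Weyl's inequality between eigenvalues and singular values gives
\begin{equation}\label{count}
\#\{z\in\spec T_\Lambda:|z|\le J\}\le CR^{\nu+d}J^{d+1},\qquad J\ge1 .
\end{equation}

\subsection{The Krein index}

Let $\mathbb D$ be an open disc with real centre, and let $P$ be the spectral projector of
$T_\Lambda$ for the eigenvalues in $\mathbb D$. The form $\langle\sigma\psi,\psi\rangle$ is
non-degenerate on the range of $P$. If $(n_+,n_-)$ is its signature there, we call
$\min(n_+,n_-)$ the \emph{index} of $\mathbb D$. A smaller disc cannot have a larger index. The
same definition applies to any matrix $\mathsf T$ with $\sigma\mathsf T$ Hermitian.

\begin{lemma}\label{krein}
{\rm(i)} Two such projectors with $\|P-P'\|<1$ have the same signature.

{\rm(ii)} Let $\mathbb D$ have centre $\theta$, radius $\rho\le\ka$ and index at most $m$.
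Assume $\|G_\Lambda\|\le A$ on $\partial\mathbb D$. Then, for $|z-\theta|\le\rho/2$,
\[
\|G_\Lambda(z)\|\le C(m)\,A\,d_\Lambda(z)^{-2m-1},\qquad
d_\Lambda(z):=\min\{1,\ka^{-1}\dist(z,\spec T_\Lambda)\}.
\]
\end{lemma}

\begin{proof}
(i) The operator $S=\sigma P$ is self-adjoint and has $n_\pm$ positive and negative
eigenvalues. Since $S\sigma S=S$, its non-zero eigenvalues have modulus at least $1$. The claim
follows from the min-max principle.

(ii) Changing the sign of the form if necessary, assume $n_-\le m$. We use Pontryagin's theorem
\cite{Pon,GLR}: on a finite dimensional space, an operator which is self-adjoint for a
non-degenerate Hermitian form with $n_-$ negative squares has an invariant non-positive
subspace $Y$ of dimension $n_-$. Apply it on the range of $P$. Let $\mathsf p$ be the
characteristic polynomial of $T_\Lambda|_Y$, and $\mathsf q=\mathsf p\bar{\mathsf p}$.

The range of $\bar{\mathsf p}(T_\Lambda)P$ is $\sigma$-orthogonal to $Y$. It is non-negative,
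because $Y$ is maximal non-positive. Thus
$\langle\sigma\mathsf q(T_\Lambda)\cdot,\cdot\rangle$ is a semi-inner product on the range of
$P$, for which $T_\Lambda$ is symmetric. The spectral theorem on the quotient by its null
space gives
\[
\mathsf q(z)\sigma G_\Lambda(z)=\sum_i\frac{S_i}{\theta_i-z}+\Phi(z),
\]
where the $\theta_i\in\mathbb D$ are real eigenvalues, $S_i\ge0$, and $\Phi$ is holomorphic on
$\overline{\mathbb D}$. Let $A'=A(2\rho)^{2n_-}$, which bounds the left side on
$\partial\mathbb D$. Cauchy integrals over $\partial\mathbb D$ give $\|\sum S_i\|\le\rho A'$,
and $\|\Phi(z)\|\le2A'$ for $|z-\theta|\le\rho/2$. By positivity, the sum has norm at most
$\rho A'/\min_i|z-\theta_i|$. Finally, $|\mathsf q(z)|\ge\dist(z,\spec T_\Lambda)^{2n_-}$.
\end{proof}

Fix $C_*$ such that $|\om\cdot\ell|\le C_*|\ell|/4$.

\begin{lemma}[\bf High energies]\label{high}
Let $\Lambda\subset[-R,R]^\nu$ with $R$ large. For $|\Re z|\ge C_*R$ we have
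$\|G_\Lambda(z)\|\le C/\min\{1,\dist(z,\spec T_\Lambda)\}$, and real-centred discs of radius at
most $1$ with centre in this region have index $0$. The eigenvalues with
$C_*R-1\le|\Re z|\le J$ are real. They are among the values of at most $CR^\nu J^d$ functions
of $\zeta$, each $C\ka R$-Lipschitz.
\end{lemma}

\begin{proof}
By symmetry let $\Re z\ge C_*R/2$. The second diagonal block of $T_\Lambda-z$ has an inverse of
norm at most $1$. Eliminating it leaves $H(z)-z$, where $H(z)=D_V-\om\cdot\ell+O(\ka)$ is
self-adjoint for real $z$, $\|\partial_zH\|\le C\ka^2$ and $\|\partial_\zeta H\|\le C\ka R$.
Each ordered eigenvalue of $H(\theta)-\theta$ decreases in $\theta$ with slope close to $-1$.
So it has at most one zero $\theta_i(\zeta)\ge C_*R/2$; put $\theta_i=C_*R/2$ if there is none.
These are the Lipschitz functions.

With $\theta=\Re z$ we have $H(z)-z=H(\theta)-\theta-i\Im z+O(\ka^2|\Im z|)$. This gives the
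resolvent bound and shows that the eigenvalues are real and semisimple. The second component of
a unit eigenvector is $O(\ka)$, and different eigenspaces are $\sigma$-orthogonal. Hence
$\sigma$ is positive on their sum.
\end{proof}

\subsection{Monotonicity up to finite rank}

We need two elementary facts. First, let $S=S_0+S_1$ be a $k\times k$ matrix with $S_0$
Hermitian and $\|S_1\|\le M$, $M\ge1$. Put $f=\det S/\det(1+|S_0|)$. Since
$\|(1+|S_0|)^{-1}S\|\le2M$ and $\|S^{-1}(1+|S_0|)\|\le1+2M\|S^{-1}\|$, we have
\begin{equation}\label{det}
|f|\le(2M)^k,\qquad\|S^{-1}\|\le(2M)^k/|f|,\qquad1/|f|\le(1+2M\|S^{-1}\|)^k .
\end{equation}
Second, let $\Phi$ be holomorphic on $|z-\theta|\le\rho$, with $\theta$ real. The maximum
principle for $(\rho^2-(z-\theta)^2)^k\Phi$ gives
\begin{equation}\label{max}
\|\Phi(z)\|\le A|\Im z|^{-k}\ \text{ on this disc}\quad\Longrightarrow\quad
\|\Phi(z)\|\le A(3/\rho)^k\ \text{ for }|z-\theta|\le\rho/2 .
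\end{equation}

\begin{lemma}\label{mono}
Let $H(z)$, $|z|<4$, be a holomorphic $n\times n$ matrix which is Hermitian for real $z$. Let
$\C^n=\F\oplus\G$ be an orthogonal splitting with $\dim\F\le m_0$. Let $0<r\le1/8$ and
$\alpha\ge1$, and assume:
\begin{itemize}
\item[\rm(i)] $\Im H_{\G\G}(z)\ge\Im z$ for $\Im z>0$;
\item[\rm(ii)] $H_{\F\G}$, $H_{\G\F}$ and $H_{\F\F}-H_{\F\F}(0)$ have norm at most $r^{-\alpha}$;
\item[\rm(iii)] $\|H(z_*)^{-1}\|\le r^{-\alpha}$ at some point with $|z_*|\le r$ and
$|\Im z_*|\ge r^\alpha$.
\end{itemize}
Then there are $q=q(m_0,\alpha)$ and a set $Z$ of at most $2n+q$ points such that
\[
\|H(z)^{-1}\|\le\big(r\min\{1,\dist(z,Z)\}\big)^{-q}\qquad\text{for }|z|\le r .
\]
\end{lemma}

\begin{proof}
Here $C$ depends on $m_0$ and $\alpha$, also in exponents. Let $k=\dim\F$.

{\sc Step 1. Pairing zeros with poles.} On the real axis, list in decreasing order the
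eigenvalues $h_i$ of $H$ and $g_i$ of $H_{\G\G}$. By interlacing, $h_i\ge g_i\ge h_{i+k}$. By
(i) the $g_i$ increase with slope at least $1$, and $\|H_{\G\G}(z)^{-1}\|\le1/|\Im z|$. So the
zeros of $\det H_{\G\G}$ in $|z|<3$, with multiplicity, are real numbers $y_1\le\dots\le y_l$,
and $g_{i_0+i}(y_i)=0$ for some fixed $i_0$.

For $i\le l-k$ we have $h_{i_0+i+k}(y_i)\le0\le h_{i_0+i+k}(y_{i+k})$. Hence $h_{i_0+i+k}$
vanishes at some $z_i\in[y_i,y_{i+k}]$. Different $i$ use different eigenvalues, so the $z_i$
are zeros of $\det H$ counted with multiplicity. Let $S=H_{\F\F}-H_{\F\G}H_{\G\G}^{-1}H_{\G\F}$,
and define $f$ as in \eqref{det} with $S_0=H_{\F\F}(0)$. Since $\det S=\det H/\det H_{\G\G}$,
\[
f=f_0\,\pi,\qquad\pi(z)=\prod_{i\le l-k}(z-z_i)\Big/\prod_{i\le l}(z-y_i),
\]
where $f_0$ is holomorphic in $|z|<3$.

{\sc Step 2. The rational factor.} Let $\delta(z)=\min\{1,\dist(z,\{y_i,z_i\})\}$. If
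$y_{i+k}\le\Re z$, then $|z-y_{i+k}|\le|z-z_i|\le|z-y_i|$. If $y_i>\Re z$, both inequalities are
reversed. At most $k$ indices are of neither type. Cancel each $z_i$ of these two types
against the farther of $y_i,y_{i+k}$ for an upper bound, and against the nearer for a lower
bound. In either case no pole is used twice, and at most $k$ zeros and $2k$ poles remain. Thus
\[
C^{-1}\delta^k\le|\pi|\le C\delta^{-2k}\qquad\text{for }|z|<3 .
\]

{\sc Step 3. The holomorphic factor.} By \eqref{det} and Step 2,
$|f_0|\le r^{-C}|\Im z|^{-2k}$ for $|z|\le2$. So \eqref{max} gives $|f_0|\le r^{-C}$ for
$|z|\le1$. By (iii), \eqref{det} and Step 2, $|f_0(z_*)|\ge r^C$. Each zero in $|z|\le3r$ gives
a Blaschke factor of the unit disc with modulus at most $5r\le r^{1/5}$ at $z_*$. Therefore
there are at most $C$ such zeros $w_i$.

The function $f_1=f_0/\prod(z-w_i)$ has no zeros in $|z|\le3r$, is bounded by $r^{-C}$, and
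satisfies $|f_1(z_*)|\ge r^C$. Harnack's inequality gives $|f_1|\ge r^C$ for $|z|\le r$. Take
$Z=\{y_i,z_i,w_i\}$. We now have the required lower bound for $|f|$, and by \eqref{max} also
$\|H_{\G\G}^{-1}\|\le C/\delta$ for $|z|\le r$. The lemma follows from \eqref{det} and the block
formula for $H^{-1}$.
\end{proof}

\section{Multiscale analysis}\label{MS}

The aim of this section is the following proposition. Write $L_N=L_{[-N,N]^\nu}(0)$.

\subsection{Multiscale proposition}

\begin{proposition}[\bf Multiscale]\label{ms}
Assume {\rm(H1)}, {\rm(H2)} and {\rm(H3)}$_3$. There are $p,s,\tau',c,C$, depending only on the
data, such that the following holds. For any admissible $b$ and small $\e$ there is
$\cG\subset\cO$ with $|\cO\setminus\cG|\le\e^c+C/K(\e)$. For $\zeta\in\cG$ the vector $\om$ is
Diophantine, and for all $N\ge1/\e$
\begin{align}
\|h\|&\le N^{\tau'}\|L_Nh\|&&\text{for even }h,\label{L1}\\
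\|h(\ell)\|&\le N^{\tau'}\|1_{|\cdot-\ell|\le\sqrt N}\,L_Nh\|+N^{-\nu-1}\|h\|
&&\text{for all }h\text{ and }N/4\le|\ell|\le N.\label{L2}
\end{align}
\end{proposition}

In this section a letter $C$ \emph{in an exponent} depends only on $d,\nu,\tau_0$.

We first discard a set of $\zeta$ of measure at most $\e$ so that, for some
$\tau_1=\tau_1(\nu,\tau_0)$,
\begin{equation}\label{dio}
|\om\cdot M\om-n|\ge\tfrac12\gamma_0|M|^{-\tau_1}\qquad\text{for all }M,n\text{ as in (H1)}.
\end{equation}
For $|M|\le\e^{-1/(\tau_0+1)}$ this follows from (H1). For larger $M$, only $|n|\le C|M|$ matter.
Since some $M_{ii}\ge1$, each pair $(M,n)$ removes a measure at most
$C\ka^{-1}|M|^{-\tau_1/2}$, and the sum is at most $\e$ if $\tau_1$ is large. Taking
$M=\ell\ell^\top$ and $n=0$ gives $|\om\cdot\ell|\ge C^{-1}|\ell|^{-\tau_1}$ for $\ell\ne0$. The
same holds for $\bmu$.

\medskip\noindent{\bf Choice of the constants.} They are fixed in this order.
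\begin{enumerate}
\item The numbers $q,q_1,m$ are produced in Section \ref{first} and depend only on the data.
\item $\chi$ is large compared with $m$ and with all the exponents $C$.
\item The integer $\tau$ is large compared with $\chi,q,q_1$, and $p=\tau+2$.
\item $\beta=100\chi^3\tau$, and $s$ is large compared with $\beta$.
\end{enumerate}
For $k\ge-2$ put
\[
R_0=\e^{-1/(2\chi\tau)},\qquad R_k=R_0^{\chi^k},\qquad\delta_k=\ka R_k^{-\tau},\qquad
\rho_{k+2}=\delta_k/6 .
\]
Thus $R_1^\tau=\e^{-1/2}$ and $\ka^{-1}=R_0^{4\chi\tau}$.

A \emph{$k$-box} is a product of integer intervals contained in
$Q_k=\{\ell\in\Z^\nu:|\ell|\le R_k\}$. There are at most $R_k^C$ of them. Define
\[
\Theta_k=\{\theta\in\R:\|G_\Lambda(\theta)\|>1/\delta_k\text{ for some $k$-box }\Lambda\},\qquad
\Theta_k^*=\{0\}\cup\big(\Theta_k\cap[-R_{k+2}^2,R_{k+2}^2]\big).
\]
We prove three properties by induction on $k\ge0$, for most $\zeta$.
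\begin{itemize}
\item[(W)$_k$] {\bf (Resolvent and index)} For every $k$-box $\Lambda$, every real-centred disc
of radius at most $\rho_k$ has index at most $m$, and
$\|G_\Lambda(z)\|\le\ka^{-1}R_k^{\tau/2}d_\Lambda(z)^{-2m-1}$ for $|\Im z|\le\rho_k$.
\item[(D)$_k$] {\bf (Decay)} For every $k$-box $\Lambda$, for $|\Im z|\le\delta_{k-1}/2$ and
$|\ell-\ell'|\ge R_k/4$, we have
$\|U^*G_\Lambda(z)(\ell,\ell')\|\le R_k^{-\beta}(1+\|G_\Lambda(z)\|)^2$.
\item[(S)$_k$] {\bf (No double resonance)} $\om\cdot\ell\notin\Theta_k^*-\Theta_k^*$ for
$R_{k+1}/4\le|\ell|\le2R_{k+2}$.
\end{itemize}
Property (W)$_k$ implies, for real $\theta$ and any $k$-box,
\begin{equation}\label{eta}
\|G_\Lambda(\theta)\|\ge(10\delta_k)^{-1}\quad\Longrightarrow\quad
\dist(\theta,\spec T_\Lambda)\le\eta_k:=10\ka R_k^{-\tau/(4m+2)} .
\end{equation}
By the choice of $\tau$, we have $\eta_k\le\ka R_{k+2}^{-C}$ for each exponent $C$ met below.

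\subsection{The first scales}\label{first}

\begin{lemma}\label{init}
{\rm(W)}$_0$ and {\rm(W)}$_1$ hold outside a set of $\zeta$ of measure at most $R_1^{-1}$.
\end{lemma}

\begin{proof}
Let $R=R_1$ and let $\Lambda$ be a $1$-box; this includes the $0$-boxes. By Lemma \ref{high} it
suffices to consider $|\Re z|\le C_*R$. The operator $T_\Lambda$ differs by $O(\ka R)$ from the
self-adjoint operator $T^0=\sigma D_V-\bmu\cdot\ell$. At distance more than $C\ka R$ from
$\spec T^0$ we have $\|G_\Lambda\|\le\ka^{-1}$, and there is nothing to prove. So fix one of the
at most $R^C$ eigenvalues $\theta_0$ of $T^0$ with $|\theta_0|\le2C_*R$, and write
$z=\theta_0+\ka\vartheta$ with $|\vartheta|\le CR$.

\smallskip
{\sc Step 0. The resonant matrix.} The eigenvectors of $T^0$ are labelled by sites
$(\ell,j,\pm)$. Let $\mathsf R$ be the span of those whose eigenvalue is within $\e$ of
$\theta_0$, and let $n=\dim\mathsf R\le R^C$. Let $H(\zeta,\vartheta)$ be the compression to
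$\mathsf R$ of
\[
\ka^{-1}\sigma(T^0-\theta_0)-\sigma(\zeta\cdot\ell+\vartheta)+UB_\zeta U^* .
\]
On $\mathsf R^\perp$, the operator $\ka^{-1}\sigma(T_\Lambda-z)$ has an inverse of norm $O(\e)$.
Eliminating this block gives
\begin{equation}\label{model}
\ka G_\Lambda(z)\sigma=H^{-1}\oplus0+O\big(\e(1+\|H^{-1}\|)^2\big)\qquad
\text{if }\|H^{-1}\|\le\e^{-1/2}.
\end{equation}

Given $\zeta_0\in\cO$ and $\vartheta_0\in\R$, substitute
\begin{equation}\label{line}
\zeta=\zeta_0+r_0\lambda\bmu,\qquad\vartheta=\vartheta_0+r_0\lambda\theta_0+t,
\end{equation}
with a constant $r_0>0$ so small that $B_\zeta$ is holomorphic and bounded for $|\lambda|<5$.
Then
\[
H=H_0-r_0\lambda D_0-t\sigma+W(\lambda).
\]
Here $H_0$ and $D_0=\sigma(\bmu\cdot\ell+\theta_0)=D_V+O(\e)$ are real and diagonal. For
$|\lambda|<4$ we have $\|W\|\le M_0$ and $\|\Im W\|\le M_0|\Im\lambda|$, where $r_0,M_0$ depend
only on the data.

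Fix $E>1+\sum\bmu_i$ with $r_0(E-1)\ge M_0+20$. Split $\mathsf R=\F\oplus\G$ and
$\G=\G_+\oplus\G_-$, where $\F$ contains the sites with $\mu_j\le E$, and $\G_\pm$ contains the
other sites of sign $\pm$. This splitting has three properties.
\begin{itemize}
\item $\dim\F\le m_0:=2\#\{j:\mu_j\le E\}$. Indeed, as $\bmu$ is Diophantine, each pair
$(j,\pm)$ occurs with at most one $\ell$.
\item $H$ does not couple $\G_+$ with $\G_-$. Their sites satisfy
$|\bmu\cdot(\ell-\ell')|\ge2E-2\e$, hence $|\ell-\ell'|>2$.
\item $-\Im H_{\G\G}\ge20\Im\lambda-|\Im t|$ for $\Im\lambda>0$.
\end{itemize}

{\sc Step 1. A sublevel estimate.} We claim that, for some $q$ depending only on the data,
\begin{equation}\label{sub}
\big|\{(\lambda,t)\in[-\tfrac18,\tfrac18]\times[-1,1]:\|H^{-1}\|>1/\delta\}\big|
\le Cn\,\delta^{1/q},\qquad0<\delta<1 .
\end{equation}
Put $\lambda=i/8$. For $|\Im t|<1$ we have $\|H_{\G\G}^{-1}\|\le1$. So the Schur complement on
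$\F$ is $S(t)=(H_0)_{\F\F}-t\sigma+S_1(t)$ with $\|S_1\|\le C'$. Define $f(t)$ as in
\eqref{det}, with $S_0=(H_0)_{\F\F}$. At some $t_1\in[0,3m_0(C'+1)]$, all diagonal entries of
$(H_0)_{\F\F}-t_1\sigma$ have modulus at least $C'+1$, so $\|S(t_1)^{-1}\|\le1$. By \eqref{det},
$f$ is locally bounded in the strip and $|f(t_1)|\ge1/C$, with bounds depending only on the
data.

The holomorphic functions obeying these bounds form a compact family which does not contain
$0$. Each of them has no zeros on some segment $[-2,2]+iy/8$ with $0\le y\le1$. By compactness,
we can choose $y$ so that $|f|\ge1/C$, and hence $\|H^{-1}\|\le C$, on this segment. For each
$t_0\in[-2,2]$, Lemma \ref{mono} now applies to $\lambda\mapsto-H(\lambda,t_0+y\lambda)$, with
$r=1/8$, $z_*=i/8$ and a fixed $\alpha$. Integrating the resulting measure estimate in $t_0$
gives \eqref{sub}.

\smallskip
{\sc Step 2. Excluded parameters.} Let $\varrho=R^{-C_1}$. We discard $\zeta$ if one of the
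following happens:
\begin{itemize}
\item for some real $\vartheta$, both $H_{\G_+\G_+}$ and $H_{\G_-\G_-}$ have an eigenvalue in
$[-3\varrho,3\varrho]$;
\item the set of real $\vartheta$ with $|\vartheta|\le CR$ and $\|H^{-1}\|>\varrho^{-3q}$ has
measure at least $\varrho^2$.
\end{itemize}
Consider a segment $|\lambda|\le1/8$ in \eqref{line}. The sum of an ordered eigenvalue of
$H_{\G_+\G_+}$ and one of $H_{\G_-\G_-}$ does not depend on $\vartheta$, and decreases in
$\lambda$ with slope at most $-1$. So the first condition removes a measure $Cn^2\varrho$ from
the segment. By \eqref{sub}, for $O(R)$ values of $\vartheta_0$, and Chebyshev's inequality, the
second removes $CRn\varrho$. Apply Fubini's theorem and sum over $\Lambda$ and $\theta_0$. The
total is at most $R^C\varrho\le R^{-1}$ for a suitable $C_1=C_1(d,\nu)$.

\smallskip
{\sc Step 3. A good contour.} Fix a remaining $\zeta$ and a real $\vartheta_1$ in the range
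considered. By symmetry we may assume that $H_{\G_-\G_-}(\vartheta_1)$ has no eigenvalue in
$[-3\varrho,3\varrho]$. For $\vartheta=\vartheta_1+\varrho w/2$ with $|w|<4$, this block has an
inverse of norm at most $1/\varrho$. Eliminate it and multiply the result by $-2/\varrho$. We get
a matrix $\tilde H(w)$ on $\F\oplus\G_+$. Its $\G_+$ block is $w$ plus a constant Hermitian
matrix, and the quantities in hypothesis (ii) of Lemma \ref{mono} are $O(\varrho^{-2})$.

By Step 2 there is a real $\vartheta_*$ within $\varrho^2$ of $\vartheta_1$ at which
$\|H^{-1}\|\le\varrho^{-3q}$. At $\vartheta_*+i\varrho^{3q}/2$ the inverse is at most twice as
large. So Lemma \ref{mono} applies to $\tilde H$, with $r=8\varrho$ and $\alpha=3q+1$. Choose a
circle $\gamma$ with centre $\vartheta_1$ and radius in $[2\varrho^2,3\varrho^2]$ which stays at
distance at least $\varrho^4$ from the exceptional points. We obtain
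\[
\|H^{-1}\|\le\varrho^{-q_1}\quad\text{on }\gamma,
\]
with an integer $q_1$ depending only on the data.

\smallskip
{\sc Step 4. The index.} Let $\mathsf T=\sigma H(\vartheta_1)$, so that
$H(\vartheta)=\sigma(\mathsf T-(\vartheta-\vartheta_1))$. Let $\psi$ be a unit vector in the
spectral subspace determined by $\gamma$. Cauchy's formula gives
$\|\mathsf T^{q_1}\psi\|\le(3\varrho^2)^{q_1+1}\varrho^{-q_1}$.

Suppose that the $\F$-components of $\psi,\mathsf T\psi,\dots,\mathsf T^{q_1-1}\psi$ vanish.
Since $\G_+$ and $\G_-$ are not coupled,
$(\mathsf T^{q_1}\psi)_{\G_-}=(\mathsf T_{\G_-\G_-})^{q_1}\psi_{\G_-}$. Therefore
$\|\psi_{\G_-}\|\le3^{q_1+1}\varrho^2<1/2$, and $\langle\sigma\psi,\psi\rangle>0$. So $\sigma$ is
positive on a subspace of codimension at most $m:=q_1m_0$, and the index is at most $m$.

By \eqref{model} and Lemma \ref{krein}(i), the disc bounded by $\theta_0+\ka\gamma$ has index at
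most $m$ for $T_\Lambda$ too, and $\|G_\Lambda\|\le2\ka^{-1}\varrho^{-q_1}$ on its boundary. As
$\tau$ is large, $C\varrho^{-q_1}\le R_0^{\tau/2}$ and $\rho_1\le\rho_0\le\ka\varrho^2$. Lemma
\ref{krein}(ii) gives (W)$_0$ and (W)$_1$.
\end{proof}

\begin{lemma}[\bf Central box]\label{central}
Outside a set of $\zeta$ of measure at most $C/K(\e)+C/R_1$, we have
$\|h\|\le\ka^{-1}R_1^\tau\|L_{Q_1}(0)h\|$ for even $h$. Here $C$ depends only on the data.
\end{lemma}

\begin{proof}
Use Step 0 above with $\Lambda=Q_1$ and $\theta_0=\vartheta=0$. Then
$\mathsf R=\mathsf R_0\oplus\mathsf R'$, where $\mathsf R_0$ is spanned by the sites
$(\pm e_i,j_i,\pm)$. The sites of $\mathsf R'$ have $|\ell|>K(\e)\ge3$, so $H$ does not couple
the two summands.

The involution which reverses $\ell$ and exchanges the two components commutes with
$\sigma T_\Lambda$ and $H$, and $U$ maps even functions to invariant vectors. The map $U^*$ sends
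the invariant vectors of $\mathsf R_0$ bijectively onto $\mathcal K$, and for these vectors
$\langle H\psi,\psi\rangle=\langle\mathcal M_\zeta U^*\psi,U^*\psi\rangle$. By \eqref{M}, $H$ has
a bounded inverse on them.

On $\mathsf R'$ use \eqref{line} with $\vartheta_0=t=0$. At $\lambda=i/8$, the Schur complement
on $\F\cap\mathsf R'$ is $H_0+O(1)$. Its diagonal part has at most $m_0$ entries, each of the
form ${\rm const}\pm\zeta_0\cdot\ell$ with $|\ell|>K(\e)$. So it has a bounded inverse unless
$\zeta_0$ lies in a union of strips of measure $C/K(\e)$. If $\zeta_0$ is outside these strips,
Lemma \ref{mono} bounds the inverse of $H$ on $\mathsf R'$ by $(CnR_1)^q$, after increasing $q$
if necessary, for all $\lambda\in[-\frac18,\frac18]$ outside a set of measure $1/R_1$. On each
line parallel to $\bmu$, the points of $\cO$ outside the strips are covered by boundedly many
such segments. Now apply Fubini's theorem, then \eqref{model} on invariant vectors, and
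\eqref{LT}.
\end{proof}

\subsection{Separation properties and off-diagonal decay}

Fix a real $\theta$ and put $\theta_\ell=\theta+\om\cdot\ell$. We call $|\theta_\ell|$ the
\emph{height} of $\ell$. Using the exponential basis in space, we call
$(\ell,\bj)\in\Z^{\nu+d}$ \emph{singular} if
$|\bj\cdot\bj-\theta_\ell^2|\le2\|V\|_{L^\infty}+4$.

\begin{lemma}[\bf Chains]\label{chain}
Assume \eqref{dio} and let $\Gamma$ be large. There is an exponent $C$ such that any sequence
of distinct singular sites, with heights at least $\Gamma^C$ and consecutive distances at most
$\Gamma$, has length at most $\Gamma^C$.
\end{lemma}

\begin{proof}
Let $n_1=1$ and $n_{i+1}=(\Gamma n_i)^{C'}$, with $C'$ chosen below. Suppose there is such a
chain with $n_{d+2}$ steps and heights at least $J=(\Gamma n_{d+2})^{\tau_1+1}$. The numbers
$\theta_\ell$ have constant sign along it. Two sites with the same $\bj$ would give
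$|\om\cdot(\ell-\ell')|\le C/J$, contradicting \eqref{dio}. So the $\bj$ are distinct.

Represent the sites by the points $P=(\theta_\ell,\bj)\in\R^{1+d}$, and let $\Phi$ be the
Minkowski form $\bj\cdot\bj'-\theta\theta'$. Since $|\Phi(P,P)|\le C$, we have
$|\Phi(P,P'-P)|\le C+C|P'-P|^2$ for any two points of the chain.

Let $(\om\cdot\ell_a,\bj_a)$ be linearly independent vectors, with integer vectors
$\ell_a,\bj_a$ of size at most $A$. Put $\mathsf J=(\bj_a\cdot\bj_b)$ and $y=(\om\cdot\ell_a)$.
Their Gram determinant for $\Phi$ is
\[
\det\mathsf J-y\cdot\operatorname{adj}(\mathsf J)y=n-\om\cdot M\om,
\]
where $n\in\Z$ and $M$ is an integer positive semidefinite matrix with $|M|\le A^C$. The
Euclidean Gram determinant is $n+\om\cdot M\om>0$, so $(M,n)\ne(0,0)$. By \eqref{dio}, the Gram
matrix for $\Phi$ has an inverse of norm at most $A^C$, for $A$ large.

We show by induction that the differences in any subchain with $n_i$ steps span a space of
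dimension at least $i$. This is clear for $i=1$. Suppose that a subchain with $n_{i+1}$ steps
spans a space $Y$ of dimension $i$. All its subchains with $n_i$ steps then span $Y$. So, for
each of its points $P$, the space $Y$ has a basis of vectors $P'-P$ of size $O(\Gamma n_i)$. By
the two estimates above, the $\Phi$-orthogonal projection of $P$ on $Y$ has norm at most
$(\Gamma n_i)^C$. Differences of points lie in $Y$, so the subchain has diameter at most
$2(\Gamma n_i)^C$. For $C'$ large it cannot contain $n_{i+1}+1$ distinct $\bj$. This completes
the induction. The case $i=d+2$ is absurd.
\end{proof}

\begin{lemma}[\bf Local identity]\label{local}
Assume {\rm(D)}$_k$. Let $Q\subset\Lambda$ be a translate of a $k$-box, and let $\ell\in Q$
satisfy $\dist(\ell,\Lambda\setminus Q)\ge R_k/2$. Assume $|\Im z|\le\delta_{k-1}/2$ and
$\|G_Q(z)\|\le R_k^{\beta/8}$. Then, with
$\mathcal E=G_Q(z)\sigma U1_Q\,b\,1_{\Lambda\setminus Q}$,
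\begin{equation}\label{res}
\psi(\ell)=\big(G_Q(z)1_Q(T_\Lambda-z)\psi\big)(\ell)-\sum_{\ell'}\mathcal E(\ell,\ell')U^*\psi(\ell').
\end{equation}
Moreover $\sum_{\ell'}\|\mathcal E(\ell,\ell')\|\le R_k^{-\beta/2}$, and
$\sum_{|\ell'-\ell|>\Gamma}\|\mathcal E(\ell,\ell')\|\le R_k^\beta\Gamma^{\nu-s}$ for
$\Gamma\ge4R_k$.
\end{lemma}

\begin{proof}
Formula \eqref{res} is the resolvent identity. In
$\mathcal E(\ell,\ell')=\sum_{\ell''\in Q}G_Q(\ell,\ell'')\sigma U\,b(\ell''-\ell')$, one of
$|\ell-\ell''|$ and $|\ell''-\ell'|$ is at least $R_k/4$. In the first case use the adjoint of
(D)$_k$ at $\bar z$. In the second case, and for the tail, use
$\|b(\ell)\|_{L^\infty}\le C\ka\langle\ell\rangle^{-s}$.
\end{proof}

In particular, the lemma applies to $Q=\Lambda\cap(\ell+Q_k)$ whenever $\Lambda$ is a product of
intervals, $\theta_\ell\notin\Theta_k$ and $|z-\theta|\le\delta_k/2$. In that case
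$\|G_Q(z)\|\le2/\delta_k$.

\begin{lemma}\label{decay}
Assume \eqref{dio}. Then {\rm(D)}$_0$ holds, and {\rm(W)}$_{k-1}$ and {\rm(D)}$_{k-1}$ imply
{\rm(D)}$_k$.
\end{lemma}

\begin{proof}
Let $R=R_k$, $\theta=\Re z$ and $\Gamma=\lfloor R^{c_1}\rfloor$, where
$c_1=c_1(d,\nu,\tau_0)$ is small. As $\chi$ is large, $\Gamma\ge4R_{k-1}$. Apply Lemma
\ref{chain} with step $10\Gamma^2$. It gives $J$ and $\Delta$, powers of $\Gamma$ between
$\Gamma^3$ and $\Gamma^C$, with this property: the singular sites of height at least $J$ split
into clusters of diameter at most $\Delta$, at mutual distance greater than $10\Gamma^2$.

Call $\ell\in\Lambda$ \emph{bad} if $\theta_\ell\in\Theta_{k-1}$. For $k=0$, call it bad if
$\theta_\ell$ is within $\e$ of some $\pm\mu_j$. There are at most $\Gamma^C$ bad points of
height at most $3J$. Indeed, by \eqref{eta} and \eqref{count} the corresponding $\theta_\ell$ lie
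in at most $\Gamma^C$ intervals of length $2\eta_{k-1}$ (length $2\e$ if $k=0$). By \eqref{dio},
each interval contains at most one $\theta_\ell$.

Let $|\ell_0-\ell_1|\ge R/4$. Let $\psi$ be the image under $G_\Lambda(z)$ of a unit vector
supported at $\ell_1$, and let $h=U^*\psi$. By \eqref{LT}, $L_\Lambda(z)h=0$ away from $\ell_1$.
We must estimate $h(\ell_0)$.

\smallskip
{\sc Two smallness criteria.} (a) Suppose that there is no bad point within $\Gamma^2$ of $\ell$,
and that $|\ell-\ell_1|>2\Gamma^2$. At every $\ell'$ within $\Gamma^2$ of $\ell$, Lemma
\ref{local} gives
\[
\|\psi(\ell')\|\le\tfrac12\sup_{|\ell''-\ell'|\le\Gamma}\|\psi(\ell'')\|+R^{-3\beta}\|\psi\| .
\]
For $k=0$ this follows from \eqref{res} with $Q=\{\ell'\}$, since then $\|G_Q\|\le2/\e$ and
$b=O(\e^2)$. Iterating $\Gamma$ times, we get $\|\psi(\ell)\|\le CR^{-3\beta}\|\psi\|$.

(b) Let $Y_i$ be the set of sites at distance greater than $i\Gamma$ from the singular sites and
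from $\{\ell_1\}\times\Z^d$. On $Y_0$ we have $(\bj\cdot\bj-(\om\cdot\ell+z)^2)h=-(V+b)h$, and the
factor on the left has modulus at least $2\|V+b\|_{L^\infty}$. Hence
$\|1_{Y_{i+1}}h\|\le\frac12\|1_{Y_i}h\|+R^{-3\beta}\|h\|$, and so
$\|1_{Y_\Gamma}h\|\le CR^{-3\beta}\|h\|$.

\smallskip
{\sc A separating set.} Since $c_1$ is small, there is $r\in[R/16,R/8]$ such that the shell
$\big||\ell-\ell_0|-r\big|\le3\Delta$ contains no bad point of height at most $3J$. Let
$X_0=\{(\ell,\bj):|\ell-\ell_0|\le r\}$. Let $X$ be the union of $X_0$ and the
$3\Gamma^2$-neighbourhoods of those clusters which come within $3\Gamma^2$ of $X_0$, all taken
inside $\Lambda\times\Z^d$. Let $\partial X$ be the set of sites within $\Gamma$ of both $X$ and
its complement.

A site of $\partial X$ satisfies $\big||\ell-\ell_0|-r\big|\le2\Delta$. It is also at distance
greater than $\Gamma^2$ from every cluster, for otherwise its $\Gamma$-neighbourhood would lie
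either inside $X$ or outside $X$. If its height is at most $2J$, criterion (a) applies. If its
height exceeds $2J$, it belongs to $Y_\Gamma$. Thus
$\|1_{\partial X}h\|\le CR^{\nu-3\beta}\|\psi\|$.

The set $X$ does not meet $\{\ell_1\}\times\Z^d$, so $L_\Lambda(z)(1_Xh)=[V+b,1_X]h$. The right
side has norm at most $C\|1_{\partial X}h\|+R^{-3\beta}\|h\|$. By \eqref{LT},
$\|h(\ell_0)\|\le\|1_Xh\|\le CR^{\nu-3\beta}\|G_\Lambda(z)\|^2$.
\end{proof}

\subsection{Measure estimates}

\begin{lemma}\label{elim}
The set of $\zeta$ for which {\rm(W)}$_k$ holds and {\rm(S)}$_k$ fails has measure at most
$C/R_k$.
\end{lemma}

\begin{proof}
Let $R=R_k$, and let $I$ be the intersection of $\cO$ with a line parallel to the $i$-th axis.

\smallskip\noindent
{\sc Claim.} \emph{Up to a set of measure $1/R$, $I$ is a union of at most $R^C$ intervals. On
each of them there are at most $R_{k+2}^C$ functions, each $\ka R^C$-Lipschitz, such that,
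whenever {\rm(W)}$_k$ holds, every point of $\Theta_k^*$ is within $R^C\eta_k$ of one of their
values.}

\smallskip
For the point $0$ take the zero function. For $|\theta|\ge C_*R$ use Lemma \ref{high}. Now let
$|\theta|\le C_*R$ and fix a $k$-box $\Lambda$. The relevant $\theta$ lie within $C\ka R$ of
$\spec T^0$. So they lie in at most $R^C$ intervals $\theta=\theta_0+\ka\vartheta$,
$0\le\vartheta\le1/R$, which do not depend on $\zeta$.

In $\ka^{-1}\sigma(T_\Lambda-\theta)$ eliminate the modes with $\mu_j>4C_*R$. This leaves a
Hermitian matrix $H(\zeta,\vartheta)$ of size at most $R^C$. It is the sum of an affine function
and a function bounded in $C^p$, and
\[
\ka^{-1}\|H^{-1}\|\le\|G_\Lambda(\theta)\|\le2\ka^{-1}\|H^{-1}\|+1 .
\]
Cut $I$ into intervals of length at most $1/R$. On each resulting rectangle in the
$(\zeta_i,\vartheta)$ plane, let $\tilde H$ be a Taylor polynomial of $H$ of degree $p-1$. Then
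$\|H-\tilde H\|\le R^{-\tau-1}$. Choose $\delta\in[3R^{-\tau},4R^{-\tau}]$ such that the
polynomial $\mathcal Q=\det(\tilde H^2-\delta^2)$ is not identically zero. Its degree $D$ is at
most $R^C$.

Let $\Sigma(\zeta)$ be the set of $\vartheta$ for which $\tilde H$ has an eigenvalue in
$(-\delta,\delta)$. It contains every $\vartheta$ with $\|G_\Lambda\|>1/\delta_k$, and
$\|G_\Lambda\|\ge(10\delta_k)^{-1}$ on it. Under (W)$_k$, \eqref{eta} and \eqref{count} give
$|\Sigma(\zeta)|\le R^C\eta_k/\ka$. So each point of $\Sigma(\zeta)$ is within this distance of a
zero of $\mathcal Q(\zeta,\cdot)$ or of an endpoint of $[0,1/R]$. For the endpoints we use
constant functions.

Let $A=R^{C_2}$, and apply B\'ezout's theorem to the irreducible factors of $\mathcal Q$. After
removing $O(D^2)$ values of $\zeta_i$, the zero set in the rectangle is, over each remaining
interval, a union of at most $D$ analytic graphs $\vartheta=f(\zeta_i)$. On each graph either
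$|f'|\le A$ throughout or $|f'|\ge A$ throughout. An interval carrying a graph of the second
kind has length at most $1/A$, and we discard it. Over all boxes and rectangles we discard at
most $R^C/A\le1/R$, for a suitable $C_2=C_2(d,\nu)$. The common refinement of these partitions
proves the claim.

\smallskip
Now let $R_{k+1}/4\le|\ell|=|\ell_i|\le2R_{k+2}$. Since $\chi$ is large, for any two functions
$f_1,f_2$ from the claim, $\om\cdot\ell+f_1-f_2$ is monotone in $\zeta_i$ with slope at least
$\ka$ in modulus. So $|\om\cdot\ell+f_1-f_2|\le2R^C\eta_k$ on a set of measure at most
$4R^C\eta_k/\ka$. The sum over $\ell$, the intervals and the pairs of functions is at most
$R_{k+2}^C\eta_k/\ka\le1/R$. The set discarded in the claim does not depend on $\ell$. Conclude
by Fubini's theorem and summation over $i$.
\end{proof}

\subsection{Multiscale step}

\begin{lemma}\label{step}
{\rm(S)}$_k$, {\rm(W)}$_{k+1}$, {\rm(D)}$_k$ and {\rm(D)}$_{k+1}$ imply {\rm(W)}$_{k+2}$.
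\end{lemma}

\begin{proof}
Let $R=R_{k+2}$ and $\rho=\rho_{k+2}$, let $\Lambda$ be a $(k+2)$-box, and let $\theta$ be real.
By Lemma \ref{high} we may assume $|\theta|\le C_*R$. By (S)$_k$, the points $\ell\in\Lambda$
with $\theta_\ell\in\Theta_k$ form a set of diameter less than $R_{k+1}/4$. Let $\ell_*$ be one
of them, or any point of $\Lambda$ if there is none. Put
\[
\Lambda'=\Lambda\cap(\ell_*+Q_{k+1}),\qquad
\Lambda_1=\{\ell\in\Lambda:|\ell-\ell_*|\le R_{k+1}/2\}.
\]
By \eqref{count} there is a circle $\gamma$ with centre $\theta$ and radius in $[2\rho,3\rho]$ at
distance at least $\rho R^{-C}$ from $\spec T_{\Lambda'}$. Note that
$3\rho=\delta_k/2\le\rho_{k+1}$. By (W)$_{k+1}$, the enclosed disc has index at most $m$ for
$T_{\Lambda'}$, and on $\gamma$
\[
\|G_{\Lambda'}\|\le A:=\ka^{-1}R_{k+1}^{\tau/2}\,(R^CR_k^\tau)^{2m+1}.
\]
By the choice of $\chi$ and $\tau$, we have $R^{\nu+1}A\le\ka^{-1}R^{\tau/2}$ and
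$A\le R_{k+1}^{\beta/8}$.

Define $\tilde G(z)$ row by row. For $\ell\in\Lambda_1$ take the row $\ell$ of $G_{\Lambda'}(z)$.
For $\ell\notin\Lambda_1$ take the row $\ell$ of $G_{\Lambda\cap(\ell+Q_k)}(z)$; these rows are
holomorphic inside $\gamma$ and bounded by $2/\delta_k\le A$. Lemma \ref{local}, at the scales
$k+1$ and $k$ respectively, shows that on $\gamma$
\[
\tilde G(z)(T_\Lambda-z)=1+O(R^\nu R_k^{-\beta/2}),\qquad\|\tilde G(z)\|\le CR^{\nu/2}A .
\]
Hence $\|G_\Lambda\|\le CR^{\nu/2}A$ on $\gamma$, and by the choice of $\beta$ also
$\|G_\Lambda-\tilde G\|\le1$ there.

Let $P_\Lambda,P_{\Lambda'}$ be the spectral projectors for $\gamma$, the second extended by
zero. Integrating over $\gamma$ gives $\|P_\Lambda-1_{\Lambda_1}P_{\Lambda'}\|\le3\rho$. The same
argument with $\Lambda'$ in place of $\Lambda$ gives
$\|P_{\Lambda'}-1_{\Lambda_1}P_{\Lambda'}\|\le3\rho$. By Lemma \ref{krein}(i), the disc has index
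at most $m$ for $T_\Lambda$. Lemma \ref{krein}(ii) then gives the bound in (W)$_{k+2}$ for
$|z-\theta|\le\rho$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ms}]
Let $\cG$ be the set where \eqref{dio}, the conclusions of Lemmas \ref{init} and \ref{central},
and all the (S)$_k$ hold. Assume the first three of these. By Lemmas \ref{decay} and \ref{step},
(S)$_0,\dots,$(S)$_{k-1}$ then imply (W)$_k$ and (D)$_k$. So Lemma \ref{elim} bounds the measure
of the set where (S)$_k$ is the first to fail. Summing gives the measure estimate, with
$c=1/(4\chi\tau)$.

Let $\zeta\in\cG$, $\Lambda=[-N,N]^\nu$, and $|h|=\sup_\ell\|h(\ell)\|$. For $R_1\le|\ell|\le N$,
choose $k$ with $R_{k+1}\le|\ell|<R_{k+2}$. By (S)$_k$ we have $\om\cdot\ell\notin\Theta_k$. Use the
resolvent identity for $L_\Lambda(0)$ on $\Lambda\cap(\ell+Q_k)$. By \eqref{LT} its error kernel
is $U^*\mathcal E$, so Lemma \ref{local} gives
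\begin{equation}\label{loc}
\|h(\ell)\|\le C\ka^{-1}N^\tau\|1_{\ell+Q_k}L_Nh\|+CR_k^{-\beta/2}|h| .
\end{equation}
Put $\tau'=\tau+\nu+6$. If $|\ell|\ge N/4$, then $(N/4)^{1/\chi^2}\le R_k\le\sqrt N$, and
\eqref{L2} follows. If $h$ is even, Lemma \ref{central} gives
\[
\|1_{Q_1}h\|\le\ka^{-1}R_1^\tau\Big(\|L_Nh\|+CR_1^\nu\sup_{|\ell|>R_1}\|h(\ell)\|\Big).
\]
Insert \eqref{loc}. Since $\ka^{-1}R_1^{\tau+\nu}R_0^{-\beta/2}\to0$, the terms containing $|h|$
can be absorbed. We get $|h|\le CN^{\tau+5}\|L_Nh\|$, which implies \eqref{L1}.
\end{proof}

\section{Proof of Theorem \ref{main}}

We solve successive Galerkin truncations of $\cF(u)=0$, extend the solutions smoothly in
$\zeta$, and apply Proposition \ref{ms} once to the result.

\subsection{Iteration}

Fix an integer $s_0>(\nu+d)/2$. Let $\Pi_N$ be the projector on $|\ell|\le N$, and let
$N_n=2^n/\e$. Put $b[u]=\ka\,\partial_ug_\e(x,u)$, and let $L_N[u]$ be the corresponding
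operator $L_N$. We call $(\zeta,u)$ \emph{$(N,\varkappa)$-good} if \eqref{L1} and \eqref{L2} hold
for $L_N[u]$ with their right sides multiplied by $\varkappa$. For $\varkappa\le4$, a
perturbation of $L_N[u]$ of norm at most $N^{-\tau'-\nu-3}$ changes $\varkappa$ into at most
$\varkappa+1$.

Let $u=\Pi_Nu$ be bounded in $H^{s_0}$ and solve $\Pi_N\cF(u)=0$. Ellipticity in $x$ and Moser's
composition estimate give $\|u\|_S\le C_S(1+N^2\|u\|_{S-2})$. Hence
\begin{equation}\label{crude}
\|u\|_S\le C_SN^S\qquad\text{for all }S .
\end{equation}
If a pair $(\zeta,u)$ satisfying \eqref{crude} is $(N,4)$-good, the same elliptic estimate bounds
the inverse of $L_N[u]$, on even functions in $H^S$, by a power of $N$. Differentiating the
Galerkin equation in $\zeta$, we then get
\begin{equation}\label{der}
\|L_N[u]^{-1}\|_{H^S\to H^S}\le C_SN^{e(S)},\qquad
\|\partial_\zeta^\alpha u\|_S\le C_{\alpha,S}N^{e(\alpha,S)} .
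\end{equation}
The exponents depend only on $\tau',\nu,d$ and the indicated arguments.

Choose, in this order, $\tau_2$ large, $\fa$ large compared with $\tau_2,p,s$, and
$\bar r\ge2\fa$. Choose $K_0\ge\bar r+3$ so large that the constant $C$ of Theorem \ref{main}
satisfies $C/K_0\le|\Xi|/4$. All these depend only on the data. Put $u_{-1}=u^{(\bar r)}$ and
$\cG_{-1}=\cO$.

\begin{proposition}[\bf Nash--Moser]\label{NM}
For $n\ge0$, let $\cG_n$ be the set of $\zeta\in\cG_{n-1}$ such that $(\zeta,u_{n-1})$ is
$(N_n,2)$-good. On the $N_n^{-\tau_2}$-neighbourhood $\cO_n$ of $\cG_n$ there is a real even
function $u_n=\Pi_{N_n}u_n$, smooth in $\zeta$, such that
\begin{equation}\label{ind}
\Pi_{N_n}\cF(u_n)=0,\qquad\|u_n-u_{n-1}\|_{s_0}\le N_n^{-\fa},\qquad
\|\cF(u_n)\|_{s_0}\le N_n^{-6\fa/5}.
\end{equation}
\end{proposition}

\begin{proof}
The last inequality holds for $n=-1$ by Lemma \ref{approx}. By \eqref{der} and the choice of
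$\tau_2$, the pair $(\zeta,u_{n-1})$ is $(N_n,3)$-good on $\cO_n$. Therefore
\begin{equation}\label{near}
(\zeta,u)\text{ is $(N_n,4)$-good whenever }\|u-u_{n-1}\|_{s_0}\le N_n^{-\fa/2}.
\end{equation}
By \eqref{der}, the map $u\mapsto u-L_{N_n}[u_{n-1}]^{-1}\Pi_{N_n}\cF(u)$ is a contraction on the
$H^{s_0}$-ball of radius $N_n^{-\fa}$ around $u_{n-1}$, in the space of real even functions
$u=\Pi_{N_n}u$. Its fixed point $u_n$ is smooth in $\zeta$, and
\begin{equation}\label{newton}
\|u_n-u_{n-1}\|_{s_0}\le CN_n^{e(s_0)}\|\cF(u_{n-1})\|_{s_0}.
\end{equation}
The bound on $\cF(u_n)$ follows from the next lemma, with $A=1$ and $\fb=\fa$.
\end{proof}

\begin{lemma}\label{tail}
Let $\fb\ge\fa$, and assume $\|u_k-u_{k-1}\|_{s_0}\le AN_k^{-\fb}$ for $0\le k\le n$. Then
$\|\cF(u_n)\|_{s_0}\le C(A,\fb)N_n^{-5\fb/4}$.
\end{lemma}

\begin{proof}
Let $N=N_n$. Let $u'=u_k$, where $k\ge0$ is the largest index with $N_k\le N^{3/4}$; if there is
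none, let $u'=u_{-1}$. Then $w=u_n-u'$ satisfies $\|w\|_{s_0}\le2AN^{-3\fb/4}$, and
\[
\cF(u_n)=\cF(u')+d\cF(u')w+\mathcal R,\qquad\|\mathcal R\|\le CN^{-3\fb/2}.
\]
By \eqref{crude}, the Fourier coefficients of $\cF(u')$ and $b[u']$ with $|\ell|\ge N^{7/8}/2$ have
a sum which is $O(N^{-\infty})$. Since $\Pi_N\cF(u_n)=0$, it follows that
$\|1_{|\ell|\ge N/8}L_N[u']w\|\le CN^{-3\fb/2}$.

By the second relation in \eqref{ind} and by \eqref{near}, $(\zeta,u')$ is $(N,4)$-good. For
$N/4\le|\ell|\le N$, apply \eqref{L2} to $1_{|\cdot-\ell|\le N^{7/8}}w$. On the ball
$|\cdot-\ell|\le\sqrt N$, this truncation changes $L_N[u']w$ by $O(N^{-\infty})$. We get
\[
\|w(\ell)\|\le CN^{\tau'-3\fb/2}+\tfrac12\sup_{|\ell'-\ell|\le N^{7/8}}\|w(\ell')\| .
\]
Iterating $\lfloor N^{1/8}/4\rfloor$ times gives $\|1_{|\ell|\ge N/2}w\|\le CN^{-4\fb/3}$. Finally,
\[
\cF(u_n)=(1-\Pi_N)\big(\cF(u')+b[u']w+\mathcal R\big),
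\]
so $\|\cF(u_n)\|\le CN^{-4\fb/3}$. Interpolate with the bound
$\|\cF(u_n)\|_{100s_0}\le CN^{100s_0+2}$, which follows from \eqref{crude}.
\end{proof}

\subsection{The set of parameters}

Let $\phi_n$ be a smooth function which equals $1$ on $\cG_n$, is supported in the
$\frac12N_n^{-\tau_2}$-neighbourhood of $\cG_n$, and satisfies
$|\partial^\alpha\phi_n|\le C_\alpha N_n^{\tau_2|\alpha|}$. Interpolate between \eqref{ind} and
\eqref{der}, both in $(\varphi,x)$ and in $\zeta$ on balls of radius $\frac12N_n^{-\tau_2}$. Since
$\fa$ is large, $\phi_n(u_n-u_{n-1})$ has norm at most $N_n^{-1}$ in $C^p(\cO;C^s)$. Hence
\[
u:=u_{-1}+\sum_{n\ge0}\phi_n(u_n-u_{n-1})=v+O(\e)\qquad\text{in }C^p(\cO;C^s),
\]
and $b[u]$ is admissible. Let $\cG$ be the set given by Proposition \ref{ms}.

If $\zeta\in\cG\cap\cG_{n-1}$, then $\phi_k(\zeta)=1$ for $k<n$, so
$\|u-u_{n-1}\|_{s_0}\le2N_n^{-\fa}$. As $(\zeta,u)$ is $(N_n,1)$-good, we get $\zeta\in\cG_n$. Thus
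$\cG\subset\bigcap_n\cG_n$. On $\cG$ we have $u=\lim u_n$, and $\cF(u)=0$ by \eqref{ind}. The set
$\Xi_\e=\mathcal A^{-1}\cG$ has the stated measure, after adjusting $c$ and $C$.

\subsection{$C^\infty$ solutions}

Fix $\zeta\in\cG$. By Lemma \ref{tail} and \eqref{newton}, a bound
$\|u_n-u_{n-1}\|_{s_0}\le AN_n^{-\fb}$ for all $n\ge0$ implies the bound $A'N_n^{-6\fb/5}$ for all
$n\ge1$. The term $n=0$ is covered by enlarging $A'$, which may then depend on $\e$. So the
differences decay faster than any power of $N_n$. By \eqref{crude} and interpolation, $u_n\to u$
in every $H^S$, and $u\in C^\infty$.

Suppose now that (H3)$_K$ holds for all $K$. For any $r'\ge\bar r$, the function $u^{(r')}$ lies
in the ball in which $u_0$ was constructed. The contraction estimate gives
$\|u_0-u^{(r')}\|_{s_0}\le C\e^{r'-e(s_0)}$. Given $\fb$, take $r'$ large and repeat the last
argument with $u^{(r')}$ in place of $u_{-1}$. The constants are now independent of $\e$, and we
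obtain $\|u-v\|_S=O(\e)$ for every $S$. Also $K(\e)\to\infty$, so $|\Xi\setminus\Xi_\e|\to0$.
Theorem \ref{main} is proved. \qed

\section{Genericity of the assumptions}

We prove Theorem \ref{mass}. The mass is used as a parameter in the usual way; compare
\cite{Ba}. We have $\mu_j=\sqrt{\lambda_j+\mathfrak m}$, and the $\Psi_j$ do not depend on
$\mathfrak m$. So (H2) holds for all $\mathfrak m$.

The functions $\sqrt{\lambda+\mathfrak m}$ with distinct $\lambda$ have distinct branch points,
and are therefore linearly independent. The tangential eigenvalues are simple. Hence none of the
analytic functions $\bmu\cdot\ell-\mu_j$ occurring in (H3)$_K$ vanishes identically, and (H3)$_K$
holds for all $K$ outside a countable set of masses.

For (H1), fix a compact interval of masses. The function
\[
f(\mathfrak m)=\bmu\cdot M\bmu-n=2\sum_{i<k}M_{ik}\bmu_i\bmu_k+\mathfrak m\operatorname{tr}M+{\rm const}
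\]
lies in the span of $1$, $\mathfrak m$ and the $\bmu_i\bmu_k$ with $i<k$. These functions are
linearly independent, again because of their branch points. Since $\operatorname{tr}M\ge1$, the
coefficient vector of $f$ has norm at least $1$. By analyticity and compactness of the unit
sphere in this finite dimensional space, there is $q$ such that, at each point, one of the
derivatives of order at most $q$ of any normalized element is bounded away from zero. It follows
that $|\{|f|<\delta\}|\le C\delta^{1/q}$, uniformly in $M$ and $n$.

Only $|n|\le C|M|$ need be considered. So (H1) fails on a set of measure at most
$C\gamma_0^{1/q}\sum_M|M|^{1-\tau_0/q}$. The sum converges for $\tau_0$ large, and we let
$\gamma_0\to0$. \qed

\end{document}
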